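\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rd}{rd}

\title[The converse of Sen's theorem]
	{Ramification growth \\ and the converse of Sen's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We show that an infinite Galois extension of a $p$-adic field
	is strictly arithmetically profinite only if it is a $p$-adic Lie extension.
	This follows from a sharp gap in the growth of the ramification filtration,
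	which we obtain from the field of norms and Lazard's criterion for analyticity.
	We also prove versions for imperfect residue fields and for number fields.
\end{abstract}

\maketitle


\section{Introduction}
Let $K$ be a field of characteristic $0$, complete under a discrete valuation,
whose residue field $k$ is perfect of characteristic $p > 0$.
Let $e$ be its absolute ramification index and put $e^{*} = p e / (p - 1)$.
Let $L / K$ be a Galois extension with group $G$ and upper ramification groups $G^{u}$.
It is called \emph{arithmetically profinite} (APF) if every $G^{u}$ is open.
In that case one sets $\psi_{L / K}(u) = \int_{0}^{u} [G^{0} : G^{w}] \, dw$,
and $L / K$ is called \emph{strictly APF} if
	\[
		\liminf_{u \to \infty} \frac{\psi_{L / K}(u)}{[G^{0} : G^{u}]} > 0.
	\]
These are the two basic conditions in the theory of the field of norms
of Fontaine and Wintenberger (\cite[\S 1.2, \S 1.4]{Win83}).

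For a single finite extension, the point where the ramification filtration ends
is detected by Fontaine's property $(\mathrm{P}_{m})$ (\cite{Fon85}),
whose study was completed by Suzuki and Yoshida (\cite{SY}).
For infinite extensions, the main link between the filtration and the structure of $G$
is Sen's theorem (\cite{Sen72}), which had been conjectured by Serre.
It says that if $L / K$ is totally ramified and $G$ is a $p$-adic Lie group,
then the ramification filtration and the Lie filtration agree up to a bounded shift.
In particular, such an extension is strictly APF.
Fesenko (\cite{Fes99}) showed that an APF Galois extension need not be a Lie extension,
and Cais, Davis and Lubin (\cite{CDL16}) constructed
many strictly APF extensions, which are typically not Galois.

We prove the converse of Sen's theorem:
the Lie property can be read from the ramification filtration,
and it is exactly the strictness condition.

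\begin{Thm}
	\label{Thm:Main}
	Let $L / K$ be an infinite Galois extension
	with group $G$ and with finite residue field extension.
	The following are equivalent:
	\begin{enumerate}
		\item \label{It:Lie}
			$G$ is a $p$-adic Lie group.
		\item \label{It:Strict}
			$L / K$ is strictly APF.
		\item \label{It:Exp}
			There is a constant $C$ such that $[G : G^{u}] \le C^{u}$ for all large $u$.
	\end{enumerate}
\end{Thm}

The new implications come from the following gap theorem,
which needs no hypothesis on the extension.
It shows that a bound on the index at a single value of $u$ already forces the Lie property.

\begin{Thm}
	\label{Thm:Gap}
	Let $L / K$ be any Galois extension, with group $G$ and wild inertia group $P$.
	If $P$ is not a $p$-adic Lie group, then
		\[
			\log_{p} [P : G^{u}] \ge p^{(u - e^{*}) / e}
			\quad \text{for all } u > e^{*}.
		\]
\end{Thm}

So the index $[G : G^{u}]$ of an infinite APF Galois extension grows
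either exponentially or at least doubly exponentially.
The right-hand side cannot be multiplied by any constant greater than $1$
(Remark \ref{Rmk:Sharp}),
and Theorem \ref{Thm:Main} is false in equal characteristic (Remark \ref{Rmk:CharP}).

Scholl (\cite{Sch06}) extended the field of norms to imperfect residue fields.
There the role of strictly APF extensions is played by strictly deeply ramified towers,
whose definition is recalled in Section \ref{Sect:Imperfect}.
The same restriction on Galois groups holds for them.

\begin{Thm}
	\label{Thm:Imperfect}
	Let $K_{0}$ be a complete discrete valuation field of characteristic $0$
	whose residue field has characteristic $p$ and a finite $p$-basis.
	If the union of a strictly deeply ramified tower $K_{0} \subset K_{1} \subset \cdots$
	is Galois over $K_{0}$, then its Galois group is a $p$-adic Lie group.
\end{Thm}

There is also a global statement.
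Write $\rd(M)$ for the root discriminant of a number field $M$.
We say that a Galois extension $L$ of a number field $F$ has \emph{polynomial growth}
if there is a constant $C$ such that $[M : F] \le C \rd(M)^{C}$
for all finite Galois subextensions $M / F$.

\begin{Thm}
	\label{Thm:Global}
	Let $F$ be a number field and let $L / F$ be a Galois extension,
	ramified at finitely many primes, whose group $G$ is pro-$p$.
	\begin{enumerate}
		\item \label{It:GlobalGap}
			If $G$ is not a $p$-adic Lie group, then there is a constant $C$ such that
			$L$ is an increasing union of finite Galois extensions $M / F$
			with $\rd(M) \le C \log [M : F]$.
		\item \label{It:GlobalPoly}
			The extension $L / F$ has polynomial growth if and only if
			$G$ is a $p$-adic Lie group and
			every infinite Galois subextension of $L / F$
			has an infinite inertia group at some prime above $p$.
	\end{enumerate}
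\end{Thm}

The Fontaine--Mazur conjecture predicts that the last condition on inertia groups is automatic.
We do not prove this; see Remark \ref{Rmk:FM}.

To see why such results should hold, consider a totally ramified extension $L / K$
whose group $G$ is a finitely generated pro-$p$ group.
Let $G = \Phi^{0} \supset \Phi^{1} \supset \cdots$ be its Frattini series.
Since $K$ has characteristic $0$, the break of a cyclic extension of degree $p$ is at most $e^{*}$.
Applying this to each layer of the series,
one finds that $G^{u} \subset \Phi^{n}$ for $u > n e^{*}$.
On the other hand, $\Phi^{n}$ lies in the term $D_{2^{n}}(G)$ of the Zassenhaus filtration.
By a theorem of Lazard, that filtration drops at every step unless $G$ is a Lie group.
So in the non-Lie case $[G : G^{u}]$ grows doubly exponentially,
which is incompatible with strictness.

This argument does not give the exponent in Theorem \ref{Thm:Gap}.
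For that we compare $G^{u}$ with the Zassenhaus filtration directly,
by bounding the ramification of unipotent representations over $\F_{p}$.
The closest earlier work on this step is due to Abrashkin,
who found the maximal break for groups of exponent $p$
and nilpotency class less than $p$ (\cite[Theorem 0.5]{Abr}).
We borrow from him the use of an automorphism of $k((t))$ with ramification number $e^{*}$,
and of weights in steps of $e^{*}$.
Logarithmic bounds of a similar shape were obtained
for torsion semistable representations by Caruso and Liu (\cite{CL11}).
The method of deforming approximate solutions of Frobenius equations goes back to \cite{Fon85}.

Section \ref{Sect:RedZas} deduces Theorems \ref{Thm:Main} and \ref{Thm:Gap}
from the comparison of the two filtrations.
Section \ref{Sect:RedUnip} reduces that comparison to unipotent representations.
Section \ref{Sect:Norms} collects what we need about the field of norms,
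and Section \ref{Sect:RedCase} treats the reduced case.
Theorems \ref{Thm:Imperfect} and \ref{Thm:Global} are proved
in Sections \ref{Sect:Imperfect} and \ref{Sect:Global}.

\begin{Notation}
	Ramification groups and the Herbrand functions $\varphi$, $\psi$
	are numbered as in \cite[Chapter IV]{Ser79};
	the upper numbering of \cite{Fon85} and \cite{SY} is larger by $1$.
	The absolute Galois group of $K$ is $G_{K}$.
	For a complete discrete valuation field $E$,
	we write $v_{E}$ for the normalized valuation and $\Order_{E}$ for the valuation ring.
	If $\sigma$ is an automorphism of $E$ that is trivial on the residue field,
	we put $i_{E}(\sigma) = v_{E}(\sigma \pi / \pi - 1)$ for a prime element $\pi$.
	In characteristic $0$, the valuation $v_{p}$ is normalized by $v_{p}(p) = 1$.
	In characteristic $p$, we put $\wp(a) = a^{p} - a$,
	and $\Fr$ raises each entry of a matrix to the $p$-th power.
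	The group of upper triangular unipotent $n \times n$ matrices is $T_{n}$.

	Homomorphisms of profinite groups are continuous and subgroups are closed.
	Finite groups count as $p$-adic Lie groups.
	For a pro-$p$ group $H$, the Zassenhaus filtration is
	$D_{m}(H) = H \cap (1 + \overline{I^{m}})$,
	where $I$ is the augmentation ideal of $\F_{p}[[H]]$.
	We use its standard properties (\cite[Chapters 11 and 12]{DDMS99}).
	It is preserved by homomorphisms, and a surjection maps $D_{m}$ onto $D_{m}$.
	The group $D_{2}$ is the Frattini subgroup,
	and $D_{m}^{p} [D_{m}, D_{m}] \subset D_{2 m}$.
	The $D_{m}$ have trivial intersection, and they are open if $H$ is finitely generated.
\end{Notation}


\section{Reduction to the Zassenhaus filtration}
\label{Sect:RedZas}
Theorems \ref{Thm:Main} and \ref{Thm:Gap} will follow from the next proposition,
whose proof occupies Sections \ref{Sect:RedUnip}--\ref{Sect:RedCase}.

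\begin{Prop}
	\label{Prop:Zas}
	Let $L / K$ be a Galois extension with group $G$ and wild inertia group $P$,
	and let $m \ge 2$ be an integer.
	Then $G^{u} \subset D_{m}(P)$ for all $u > e^{*} + e \log_{p}(m - 1)$.
\end{Prop}

We combine it with two known theorems.
The first is Lazard's criterion
(\cite{Laz65}; see \cite[Theorem 11.4 and Corollary 8.34]{DDMS99}):
a finitely generated pro-$p$ group $H$ is a $p$-adic Lie group
if and only if $D_{m}(H) = D_{m + 1}(H)$ for some $m$.
It implies that a pro-$p$ group $H$ that is not a $p$-adic Lie group satisfies
	\begin{equation}
		\label{Eq:Lazard}
		[H : D_{m}(H)] \ge p^{m} \quad \text{for all } m \ge 2.
	\end{equation}
Indeed, if $H$ is not finitely generated, then $[H : D_{2}(H)]$ is infinite.
Otherwise this index is at least $p^{2}$, because $H$ is not procyclic,
and every later step contributes at least $p$.

The second is Sen's theorem (\cite{Sen72}).
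Suppose that $L / K$ is totally ramified,
that $G$ is an infinite $p$-adic Lie group,
and that $U \subset G$ is an open normal uniform subgroup.
Then there is a constant $c$ such that
	\begin{equation}
		\label{Eq:Sen}
		G^{n e + c} \subset U^{p^{n}} \subset G^{n e - c}
		\quad \text{for all large } n.
	\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm:Gap}]
	Let $m$ be the least integer with $m \ge p^{(u - e^{*}) / e}$.
	Then $m \ge 2$ and $u > e^{*} + e \log_{p}(m - 1)$.
	Proposition \ref{Prop:Zas} and \eqref{Eq:Lazard} give
	$[P : G^{u}] \ge [P : D_{m}(P)] \ge p^{m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
	$(\ref{It:Lie}) \implies (\ref{It:Strict})$.
	This is the known direction.
	Let $r > 0$ be the dimension of $G$.
	By \eqref{Eq:Sen} applied to the open subgroup $G^{0}$,
	the index $[G^{0} : G^{u}]$ lies between two positive multiples of $p^{r u / e}$.
	For large $u$, the same is then true of its integral $\psi_{L / K}(u)$.

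	$(\ref{It:Strict}) \implies (\ref{It:Exp})$.
	There is a constant $a$ with $[G^{0} : G^{u}] \le a \psi_{L / K}(u)$ for large $u$.
	The left-hand side is the derivative of $\psi_{L / K}$ outside a discrete set.
	Hence $\psi_{L / K}(u) = O(\exp(a u))$, and so $[G : G^{u}] = O(\exp(a u))$.

	$(\ref{It:Exp}) \implies (\ref{It:Lie})$.
	The wild inertia group $P$ contains $G^{u}$ for all $u > 0$, so it is open.
	We have $\log_{p} [P : G^{u}] = O(u)$.
	By Theorem \ref{Thm:Gap}, $P$ is a $p$-adic Lie group, and therefore so is $G$.
\end{proof}


\section{Reduction to unipotent representations}
\label{Sect:RedUnip}
We now show that Proposition \ref{Prop:Zas} follows from a statement about matrices.

\begin{Prop}
	\label{Prop:Unip}
	Assume that $k$ is algebraically closed
	and that $K$ contains a primitive $p$-th root of unity $\zeta_{p}$.
	Let $s \ge 1$.
	Then every homomorphism $\rho \colon G_{K} \to T_{s + 1}(\F_{p})$
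	is trivial on $G_{K}^{u}$ for $u > e^{*} + e \log_{p} s$.
\end{Prop}

When $k$ is algebraically closed, $G_{K}$ has cohomological dimension at most $1$
(\cite[Chapter II, \S 3.3]{Ser02}).
So every homomorphism from $G_{K}$ lifts along every surjection of pro-$p$ groups
(\cite[Chapter I, \S 3.4]{Ser02}).
We call this the lifting property.

\begin{proof}[Proof that Proposition \ref{Prop:Unip} implies Proposition \ref{Prop:Zas}]
	Both $G^{u}$ and $D_{m}(P)$ are the inverse limits
	of the corresponding groups for the finite Galois subextensions.
	So we may assume that $L / K$ is finite.
	Take the compositum of $K(\zeta_{p})$, the maximal unramified extension of $K$
	and the maximal tame subextension of $L / K$.
	Let $K'$ be its completion and $n$ its ramification index over $K$.
	Then $\Gal(L K' / K') = P$ and $\Gal(L K' / K')^{n u} = G^{u}$ for $u > 0$,
	while $e$ and $e^{*}$ are multiplied by $n$.
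	So we may assume that $k$ is algebraically closed, $\zeta_{p} \in K$ and $G = P$.

	Write $G$ as a quotient of the free pro-$p$ group $\cF$ on $x_{1}, \dots, x_{r}$,
	and lift $G_{K} \to G$ to $\tilde{\rho} \colon G_{K} \to \cF$.
	Let $g \in G_{K}^{u}$, where $u > e^{*} + e \log_{p}(m - 1)$.
	It suffices to show that $\tilde{\rho}(g) \in D_{m}(\cF)$.

	Suppose not.
	The algebra $\F_{p}[[\cF]]$ is the ring of power series
	in the non-commuting variables $X_{j} = x_{j} - 1$.
	Hence some monomial $X_{j_{1}} \cdots X_{j_{s}}$ with $1 \le s \le m - 1$
	has a non-zero coefficient in $\tilde{\rho}(g)$.
	Send $X_{j}$ to the matrix of size $s + 1$
	that has $1$ in position $(l, l + 1)$ for each $l$ with $j_{l} = j$, and $0$ elsewhere.
	The entry in position $(1, s + 1)$ of the image of a power series
	is its coefficient of $X_{j_{1}} \cdots X_{j_{s}}$.
	Composing with $\tilde{\rho}$, we get a homomorphism $G_{K} \to T_{s + 1}(\F_{p})$
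	that is non-trivial on $g$.
	This contradicts Proposition \ref{Prop:Unip}.
\end{proof}


\section{Preliminary results on the field of norms}
\label{Sect:Norms}
In this section and the next, $k$ is algebraically closed and $\zeta_{p} \in K$.
Then $e / (p - 1) = v_{K}(\zeta_{p} - 1)$ is an integer,
so $e^{*}$ is a positive integer divisible by $p$.

The following theorem is taken from
\cite[Proposition 1.2.3, Th\'eor\`emes 2.1.3, 3.1.2, 3.2.2 and Corollaire 3.3.4]{Win83}.

\begin{Thm}
	\label{Thm:Norms}
	Let $L / K$ be an infinite APF Galois extension with group $G$.
	\begin{enumerate}
		\item \label{It:NormsAction}
			The field of norms $X(L)$ is isomorphic to $k((t))$.
			The group $G$ acts faithfully on it by continuous $k$-automorphisms, and
			$G^{u} = \{ g \in G \mid i_{X(L)}(g) \ge \psi_{L / K}(u) \}$ for $u \ge 0$.
		\item \label{It:NormsEquiv}
			Every finite extension $M$ of $L$ is APF over $K$.
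			The assignment $M \mapsto X(M)$ is functorial for $K$-isomorphisms,
			and gives an equivalence between the finite extensions of $L$
			and the finite separable extensions of $X(L)$.
	\end{enumerate}
\end{Thm}

Suppose that $M$ in (\ref{It:NormsEquiv}) is Galois over $K$ with group $\cG$.
Give $H = \Gal(M / L)$ the ramification filtrations of $\Gal(X(M) / X(L))$.
Then
	\begin{equation}
		\label{Eq:Herbrand}
		\psi_{L / K} = \varphi_{X(M) / X(L)} \circ \psi_{M / K},
		\qquad
		H \cap \cG^{u} = H^{\psi_{L / K}(u)}.
	\end{equation}
Indeed, (\ref{It:NormsAction}) gives $H \cap \cG^{u} = H_{\psi_{M / K}(u)}$.
So the composite function has derivative
$[\cG : \cG^{u}] / [H : H \cap \cG^{u}] = [G : G^{u}]$, and both formulas follow.

We will apply this to one particular $\Z_{p}$-extension.

\begin{Prop}
	\label{Prop:Tower}
	There is a $\Z_{p}$-extension $K_{\infty} / K$ with the following properties.
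	Let $\gamma$ be a topological generator of its group $\Gamma$,
	and put $E = X(K_{\infty})$ and $\psi = \psi_{K_{\infty} / K}$.
	Then $i_{E}(\gamma^{p^{n}}) = p^{n} e^{*} = \psi(e^{*} + n e)$ for all integers $n \ge 0$, and
		\[
			\psi(u) \ge e^{*} p^{(u - e^{*}) / e} \quad \text{for all } u \ge e^{*}.
		\]
\end{Prop}

\begin{proof}
	Adjoining a $p$-th root of a prime element of $K$
	gives a cyclic extension $K_{1}$ of degree $p$
	with break $v_{K_{1}}(\zeta_{p} - 1) = e^{*}$.
	By the lifting property, it is the first layer of a $\Z_{p}$-extension
	$K_{\infty} = \bigcup K_{n}$, which is APF by \eqref{Eq:Sen}.

	By Theorem \ref{Thm:Norms} (\ref{It:NormsAction}),
	$i_{E}(\gamma^{p^{n}})$ is the largest lower break of $K_{n + 1} / K$,
	that is, the break of $K_{n + 1} / K_{n}$.
	Hence it equals $e^{*}$ for $n = 0$,
	and in general it is at most $v_{K_{n + 1}}(p) / (p - 1) = p^{n} e^{*}$
	(\cite[Chapter IV, \S 2, Exercise 3]{Ser79}).
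	The operator $\gamma - 1$ raises valuations in $E$ by at least $e^{*}$,
	and $\gamma^{p^{n}} - 1 = (\gamma - 1)^{p^{n}}$ on $E$.
	This gives the opposite inequality.

	It follows that $\psi(e^{*}) = e^{*}$ and that
	$\psi$ has slope $p^{n + 1}$ while it increases from $p^{n} e^{*}$ to $p^{n + 1} e^{*}$.
	This takes an interval of length $e$.
	So $\psi$ agrees with the convex function $e^{*} p^{(u - e^{*}) / e}$
	at the points $e^{*} + n e$ and is linear between them.
\end{proof}


\section{The reduced case}
\label{Sect:RedCase}
We keep $K_{\infty}$, $\Gamma$, $\gamma$, $E$ and $\psi$ from Proposition \ref{Prop:Tower}.
Fix a homomorphism $\rho \colon G_{K} \to T(\F_{p})$, where $T = T_{s + 1}$.
Let $M$ be the compositum of $K_{\infty}$ and the fixed field of the kernel of $\rho$.
Put $\cG = \Gal(M / K)$, $E' = X(M)$ and $H = \Gal(M / K_{\infty}) = \Gal(E' / E)$.
We write $v$ for $v_{E}$ and for its extension to $E'$.

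By the additive form of Hilbert's Theorem 90 and induction on the central series of $T$,
the set $H^{1}(H, T(E'))$ is trivial.
So there is a matrix $X \in T(E')$ with $h(X) = X \rho(h)$ for all $h \in H$.
We are free to multiply $X$ on the left by an element of $T(E)$.
Put
	\[
		A = \Fr(X) X^{-1},
		\qquad
		B_{g} = g(X) \rho(g)^{-1} X^{-1} \quad (g \in \cG).
	\]
These matrices are fixed by $H$, so they lie in $T(E)$.
The matrix $B_{g}$ depends only on the image of $g$ in $\Gamma$, and it does so continuously.
The definitions give
	\begin{equation}
		\label{Eq:PhiGamma}
		B_{g g'} = g(B_{g'}) B_{g},
		\qquad
		g(A) B_{g} = \Fr(B_{g}) A.
	\end{equation}
For an upper triangular matrix $Z$, define
	\[
		w(Z) = \min_{j \le l} \bigl( v(Z_{j l}) + (l - j) e^{*} \bigr).
	\]
Then $w(Z Z') \ge w(Z) + w(Z')$.
If $w(Z) > s e^{*}$, then all entries of $Z$ have positive valuation.

\begin{proof}[Proof of Proposition \ref{Prop:Unip}]
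	By Lemma \ref{Lem:Poles} below, we may choose $X$ so that
	$w(A) \ge 0$ and $w(B_{\gamma} - 1) \ge e^{*}$.
	Let $u > e^{*} + e \log_{p} s$ and $g \in \cG^{u}$.
	Put $y = \psi(u)$.
	By Proposition \ref{Prop:Tower}, we have $y > s e^{*}$.

	First we show that the entries of $B_{g} - 1$ have positive valuation.
	Write $\Gamma^{u} = \Gamma^{p^{n}}$.
	Then $p^{n} e^{*} = i_{E}(\gamma^{p^{n}}) \ge y$.
	Consider the additive operator $S(Z) = \gamma(Z) B_{\gamma}$
	on upper triangular matrices over $E$.
	Since
		\[
			(S - 1)(Z) = (\gamma(Z) - Z) B_{\gamma} + Z (B_{\gamma} - 1),
		\]
	the operator $S - 1$ raises $w$ by at least $e^{*}$.
	By \eqref{Eq:PhiGamma},
	$B_{\gamma^{p^{n}}} - 1 = (S^{p^{n}} - 1)(1) = (S - 1)^{p^{n}}(1)$.
	Hence $w(B_{\gamma^{p^{n}}} - 1) \ge p^{n} e^{*} > s e^{*}$.
	This proves the claim for $\gamma^{p^{n}}$.
	By \eqref{Eq:PhiGamma} and continuity, it holds for all elements of $\Gamma^{p^{n}}$,
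	and so for $g$.

	Next we join $g$ to the identity by a line.
	Let $\pi$ be a prime element of $E'$ and let $\lambda$ be a variable.
	Extend $v$ to the integral domain $R = k[\lambda]((\pi))$
	as the order in $\pi$ divided by $|H|$.
	Put $x = \psi_{M / K}(u)$.
	Then $i_{E'}(g) \ge x > 0$, so there is a continuous $k$-algebra homomorphism
		\[
			\theta \colon E' \to R,
			\qquad
			\theta(\pi) = \pi + \lambda (g \pi - \pi).
		\]
	It preserves $v$.
	It specializes to the identity at $\lambda = 0$ and to $g$ at $\lambda = 1$.

	We estimate $\theta$ on $E$ by the computation that underlies
	property $(\mathrm{P}_{m})$ (\cite[\S 1]{Fon85}).
	Let $f$ be the minimal polynomial of $\pi$ over $E$.
	Its constant term $t$ is a prime element of $E$, and its coefficients lie in $k[[t]]$.
	Applying $\theta$ to $f(\pi) = 0$, we see that
	$f(\theta \pi)$ is $t - \theta t$ times an element of $1 + \pi k[\lambda][[\pi]]$.
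	Therefore, by \eqref{Eq:Herbrand},
		\begin{align*}
			v(\theta t - t)
			&= \sum_{h \in H} v(\theta \pi - h \pi)
			\ge 1 + \frac{1}{|H|} \sum_{h \in H} \min(x, i_{E'}(h)) \\
			&= 1 + \varphi_{E' / E}(x)
			= 1 + y.
		\end{align*}
	Hence $v(\theta a - a) \ge v(a) + y$ for all $a \in E$, and so $w(\theta(A) - A) \ge y$.

	Now we solve the equation
		\begin{equation}
			\label{Eq:Transport}
			\theta(A) Y = \Fr(Y) A
		\end{equation}
	for $Y \in T(R)$ with $v(Y_{j l}) \ge y - (l - j) e^{*}$ for $j < l$.
	Note that these lower bounds are positive.
	The entry $(j, l)$ of \eqref{Eq:Transport} reads
		\[
			Y_{j l} - Y_{j l}^{p}
			=
			A_{j l} - \theta(A_{j l})
			+ \sum_{j < q < l} \bigl( Y_{j q}^{p} A_{q l} - \theta(A_{j q}) Y_{q l} \bigr).
		\]
	By induction on $l - j$, the right-hand side $z$ is already defined
	and has $v(z) \ge y - (l - j) e^{*} > 0$.
	We take $Y_{j l} = z + z^{p} + z^{p^{2}} + \cdots$.

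	The map $\wp$ is injective on elements of positive valuation.
	So the same induction shows that, after specializing $\lambda$ to $0$ or $1$,
	equation \eqref{Eq:Transport} has only one solution in $T(E')$
	that is congruent to $1$ modulo $\pi$.
	Hence $Y|_{\lambda = 0} = 1$.
	By \eqref{Eq:PhiGamma} and the first step, $Y|_{\lambda = 1} = B_{g}$.

	Finally, put $C = X^{-1} Y^{-1} \theta(X) \in T(R)$.
	By \eqref{Eq:Transport},
		\[
			\Fr(C) = X^{-1} A^{-1} \Fr(Y)^{-1} \theta(A) \theta(X) = C.
		\]
	Since $R$ is an integral domain, $C$ lies in $T(\F_{p})$,
	so it does not depend on $\lambda$.
	Its value at $\lambda = 0$ is $1$,
	and its value at $\lambda = 1$ is $X^{-1} B_{g}^{-1} g(X) = \rho(g)$.
	Thus $\rho(g) = 1$.
\end{proof}

\begin{Lem}
	\label{Lem:Poles}
	The matrix $X$ can be chosen so that $w(A) \ge 0$ and $w(B_{\gamma} - 1) \ge e^{*}$.
\end{Lem}

\begin{proof}
	Write $B = B_{\gamma}$.
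	By induction on $d \ge 1$, we arrange that
		\[
			v(A_{j l}) \ge - d e^{*},
			\qquad
			v(B_{j l}^{p}) \ge - (d - 1) e^{*}
			\qquad \text{whenever } l - j = d.
		\]
	The second inequality implies $v(B_{j l}) \ge - (d - 1) e^{*}$,
	so this will prove the lemma.

	Replace $X$ by $(1 + N) X$, where $N$ has entries in $E$ that vanish unless $l - j = d$.
	This does not change the entries of $A$ and $B$ with $l - j < d$,
	and it adds $\wp(N_{j l})$ to $A_{j l}$ when $l - j = d$.
	Since $k$ is algebraically closed, we may therefore assume that
	each such entry $a = A_{j l}$ is either $0$ or has negative valuation prime to $p$.
	Put $b = B_{j l}$.
	By \eqref{Eq:PhiGamma},
		\[
			(\gamma a - a) - \wp(b)
			=
			\sum_{j < q < l} \bigl( B_{j q}^{p} A_{q l} - \gamma(A_{j q}) B_{q l} \bigr).
		\]
	By the induction hypothesis, the right-hand side has valuation at least $- (d - 1) e^{*}$.

	Suppose that $v(a) < - d e^{*}$.
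	As $v(a)$ is prime to $p$ and $i_{E}(\gamma) = e^{*}$,
	we have $v(\gamma a - a) = v(a) + e^{*} < - (d - 1) e^{*}$.
	Hence $v(\wp(b)) = v(a) + e^{*}$.
	This number is negative, and it is prime to $p$ because $p$ divides $e^{*}$.
	That is impossible for an element of $\wp(E)$.
	So $v(a) \ge - d e^{*}$.
	Then $\gamma a - a$ and $\wp(b)$ have valuation at least $- (d - 1) e^{*}$,
	and so does $b^{p}$.
\end{proof}

This completes the proofs of Theorems \ref{Thm:Main} and \ref{Thm:Gap}.

\begin{Rmk}
	\label{Rmk:Sharp}
	Over the field $K$ of this section, there is an APF extension $L / K$
	whose Galois group $G$ is pro-$p$, is not a Lie group, and satisfies
		\[
			\log_{p} [G : G^{e^{*} + n e}] = p^{n} + n \quad \text{for all } n \ge 1.
		\]
	Theorem \ref{Thm:Gap} gives the lower bound $p^{n}$ here, so it is asymptotically sharp.

	To construct $L$, let $a \in E$ have valuation $- r < 0$ with $r$ prime to $p$.
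	We claim that $a \equiv (\gamma - 1) a' \pmod{\wp(E)}$
	for some $a' \in E$ of valuation $- r - e^{*}$.
	For a suitable $c \in k^{\times}$,
	the element $a - (\gamma - 1)(c t^{- r - e^{*}})$ has valuation greater than $- r$.
	Modulo $\wp(E)$, it is either $0$ or has a pole of order less than $r$ and prime to $p$.
	So the claim follows by induction on $r$.

	Starting from $a_{1} = t^{-1}$, we obtain $a_{j} \in E$ with
	$v(a_{j}) = - 1 - (j - 1) e^{*}$,
	$(\gamma - 1) a_{1} \equiv 0$ and $(\gamma - 1) a_{j + 1} \equiv a_{j}$.
	Their classes in $E / \wp(E)$ are linearly independent over $\F_{p}$,
	and the first $j$ of them span a $\Gamma$-stable subspace for each $j$.
	By Theorem \ref{Thm:Norms} (\ref{It:NormsEquiv}),
	they define an infinite elementary abelian extension $L / K_{\infty}$ that is Galois over $K$.
	In particular, $G$ is not a Lie group.
	The upper breaks over $E$ are the numbers $1 + (j - 1) e^{*}$,
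	each with a quotient of order $p$.
	Exactly $p^{n}$ of them are less than $\psi(e^{*} + n e) = p^{n} e^{*}$.
	Since $[\Gamma : \Gamma^{e^{*} + n e}] = p^{n}$,
	the formula follows from \eqref{Eq:Herbrand}.
\end{Rmk}

\begin{Rmk}
	\label{Rmk:CharP}
	Over $k((t))$, the equations $\wp(z) = t^{- 1 - j p}$ for $j \ge 0$
	define an infinite elementary abelian extension
	for which $[G : G^{u}]$ lies between two positive multiples of $p^{u / p}$.
	It is strictly APF, but it is not a Lie extension.
\end{Rmk}


\section{Imperfect residue fields}
\label{Sect:Imperfect}
Let $K_{0}$ be as in Theorem \ref{Thm:Imperfect},
and let $d$ be the size of a $p$-basis of its residue field.
For finite extensions $N \supset N'$ of $K_{0}$,
write $\Omega_{N / N'}$ for the module of differentials of $\Order_{N}$ over $\Order_{N'}$.
A tower $K_{0} \subset K_{1} \subset \cdots$ of finite extensions
is \emph{strictly deeply ramified} (\cite[\S 1.3]{Sch06})
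if there are an index $n_{0}$ and an element $\xi \in K_{n_{0}}$ with $0 < v_{p}(\xi) \le 1$
such that, for all $n \ge n_{0}$, we have $[K_{n + 1} : K_{n}] = p^{d + 1}$ and a surjection
	\[
		\Omega_{K_{n + 1} / K_{n}} \to (\Order_{K_{n + 1}} / \xi)^{d + 1}.
	\]
Let $L$ be the union of such a tower, and assume that it is Galois over $K_{0}$ with group $G$.
Passing to an open subgroup, we may assume that $n_{0} = 0$.
Then $G$ is a pro-$p$ group.
Put $\eta = v_{p}(\xi)$ and fix an integer $c \ge 4 / \eta$.

\begin{Prop}
	\label{Prop:Absorb}
	Every cyclic extension $N / K_{n}$ of degree $p$ inside $L$ is contained in $K_{n + c}$.
\end{Prop}

This implies Theorem \ref{Thm:Imperfect}.
Indeed, it says that $\Gal(L / K_{n + c})$ lies in the Frattini subgroup of $\Gal(L / K_{n})$.
By induction, $\Gal(L / K_{j c}) \subset D_{2^{j}}(G)$ for all $j$.
Hence $[G : D_{2^{j}}(G)] \le p^{(d + 1) c j}$.
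For large $j$ this violates \eqref{Eq:Lazard}, so $G$ is a $p$-adic Lie group.

The proof of the proposition uses an argument of Faltings (\cite[Chapter I, \S 1]{Fal88}),
which also appears in \cite{Sch06}.
We normalize lengths so that $\Order_{N} / a$ has length $v_{p}(a)$.
The length $\delta(N / N')$ of $\Omega_{N / N'}$ is the valuation $v_{p}$ of the different
(see \cite{dS97}).
So it is additive in towers, and for $N \supset N' \supset N''$ the right exact sequence
	\[
		0 \to \Order_{N} \otimes \Omega_{N' / N''} \to \Omega_{N / N''} \to \Omega_{N / N'} \to 0
	\]
is exact on the left as well.
The module $\Omega_{N / N'}$ is generated by the differentials
of lifts of a relative $p$-basis of the residue field and of a prime element.
The latter is not needed if the ramification index is $1$.
So $\Omega_{N / N'}$ is generated by $d + 1$ elements,
and by $r$ elements if $[N : N'] = p^{r}$.

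\begin{proof}[Proof of Proposition \ref{Prop:Absorb}]
	Let $r \ge n$ be the largest index with $N \not\subset K_{r}$.
	For $n \le m \le r$, put $N_{m} = N K_{m}$ and $\delta_{m} = \delta(N_{m} / K_{m})$.
	The extension $N_{m} / K_{m}$ has degree $p$.
	So $\Order_{N_{m}} = \Order_{K_{m}}[x]$,
	where $x$ is a prime element or lifts a generator of the residue field extension.
	Let $f$ be its minimal polynomial.
	In both cases, the valuation of a $K_{m}$-linear combination of $1, x, \dots, x^{p - 1}$
	is the least valuation of its terms.
	Hence
		\begin{equation}
			\label{Eq:Upper}
			\delta_{m} = v_{p}(f'(x)) \le v_{p}(p x^{p - 1}) < 2.
		\end{equation}

	We have $K_{r} \subset N_{r} \subset K_{r + 1}$.
	Consider the image of a generator of $\Omega_{N_{r} / K_{r}}$
	in $(\Order_{K_{r + 1}} / \xi)^{d + 1}$.
	The quotient by this element is a quotient of $\Omega_{K_{r + 1} / N_{r}}$,
	so it is generated by $d$ elements.
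	The element therefore has a unit coordinate, and
		\begin{equation}
			\label{Eq:Lower}
			\delta_{r} \ge \eta.
		\end{equation}

	Now let $n \le m < r$ and $\Order = \Order_{N_{m + 1}}$.
	The module $\Omega = \Omega_{N_{m + 1} / K_{m}}$ has the submodules
	$\Omega_{1} = \Order \otimes \Omega_{K_{m + 1} / K_{m}}$ and
	$\Omega_{2} = \Order \otimes \Omega_{N_{m} / K_{m}}$.
	The $\xi$-torsion of $\Omega_{1}$ has length at least $(d + 1) \eta$,
	and that of $\Omega$ has length at most $(d + 1) \eta$.
	So $\Omega_{1}$ contains all the $\xi$-torsion of $\Omega$.
	The module $\Omega_{2}$ is generated by $d x$ and has length $\delta_{m}$.
	Hence its image $\Order \, d x$ in $\Omega / \Omega_{1} = \Omega_{N_{m + 1} / K_{m + 1}}$
	has length at most $\delta_{m} - \min(\eta, \delta_{m})$.

	The conductor of $\Order_{K_{m + 1}}[x]$ in $\Order$ is generated by an element $a$
	with $v_{p}(a) = \delta_{m} - \delta_{m + 1}$ (\cite[Chapter III, \S 6]{Ser79}).
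	For $z \in \Order$, we have $a \, d z = d(a z) - z \, d a \in \Order \, d x$.
	So the cyclic module $\Omega_{N_{m + 1} / K_{m + 1}} / \Order \, d x$
	has length at most $\delta_{m} - \delta_{m + 1}$.
	Adding the two lengths, we obtain
		\[
			\delta_{m + 1} \le \delta_{m} - \tfrac{1}{2} \min(\eta, \delta_{m}).
		\]
	Thus the $\delta_{m}$ decrease, and they are all at least $\eta$ by \eqref{Eq:Lower}.
	With \eqref{Eq:Upper}, this gives $\eta < 2 - (r - n) \eta / 2$.
	Hence $r + 1 \le n + c$.
\end{proof}


\section{Number fields}
\label{Sect:Global}
Let $L / F$ and $G$ be as in Theorem \ref{Thm:Global}.
For a finite Galois subextension $M / F$ and a finite prime $v$ of $F$,
let $d_{v}(M)$ be the valuation of the local different, normalized for $F_{v}$.
Then
	\begin{equation}
		\label{Eq:Rd}
		\rd(M) = \rd(F) \prod_{v} (N v)^{d_{v}(M) / [F : \Q]}.
	\end{equation}
Suppose that $v$ ramifies in $M$, with decomposition group $\Delta$
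and largest upper break $u_{v}(M)$.
Hilbert's formula for the different becomes
$d_{v}(M) = \int_{-1}^{u_{v}(M)} (1 - |\Delta^{w}|^{-1}) \, dw$, so that
	\begin{equation}
		\label{Eq:Different}
		\tfrac{1}{2} (u_{v}(M) + 1) \le d_{v}(M) \le u_{v}(M) + 1.
	\end{equation}
For $v \nmid p$ the ramification is tame, and $d_{v}(M) \le 1$.
For $v \mid p$ we write $e_{v}$ for the absolute ramification index of $F_{v}$.
The use of Sen's theorem to relate root discriminants to the Fontaine--Mazur conjecture
is found in the work of Hajir and Maire (\cite{HM02}).

\begin{proof}[Proof of Theorem \ref{Thm:Global}]
	(\ref{It:GlobalGap}).
	By Hermite's theorem, $L / F$ has finitely many subextensions of degree $p$.
	So $G$ is finitely generated.
	The fixed fields $M_{m}$ of the groups $D_{m}(G)$, for $m \ge 2$,
	are therefore finite over $F$, and their union is $L$.
	Let $v \mid p$ and let $P \subset G$ be a wild inertia group above $v$.
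	Since $D_{m}(P) \subset D_{m}(G)$,
	Proposition \ref{Prop:Zas} and \eqref{Eq:Different} give
	$d_{v}(M_{m}) \le 1 + e_{v} (2 + \log_{p} m)$.
	We have $\prod_{v \mid p} (N v)^{e_{v}} = p^{[F : \Q]}$.
	So \eqref{Eq:Rd} gives $\rd(M_{m}) = O(m)$,
	while \eqref{Eq:Lazard} gives $[M_{m} : F] \ge p^{m}$.

	(\ref{It:GlobalPoly}).
	Assume that $L / F$ has polynomial growth.
	Then $G$ is a Lie group by (\ref{It:GlobalGap}).
	If a Galois subextension has finite inertia groups at all primes above $p$,
	then its finite Galois subextensions have bounded root discriminants by \eqref{Eq:Rd}.
	They thus have bounded degrees, and the subextension is finite.

	Conversely, assume the two conditions.
	We may assume that $G$ is infinite.
	Let $U$ be an open normal uniform subgroup of $G$, and let $\mathfrak{g}$ be its Lie algebra.
	Let $\mathfrak{n} \subset \mathfrak{g}$ be the span of the Lie algebras
	of all the inertia groups above $p$.
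	It is stable under $G$, so it is an ideal,
	and $\exp(\mathfrak{n} \cap \log U)$ is a normal subgroup of $G$
	with Lie algebra $\mathfrak{n}$.
	In the quotient by this subgroup, the inertia groups above $p$ are finite.
	By assumption the quotient is finite, so $\mathfrak{n} = \mathfrak{g}$.

	We can therefore choose $g_{1}, \dots, g_{r} \in U$, each in an inertia group above $p$,
	whose logarithms form a basis of $\mathfrak{g}$.
	After raising them to a common $p$-power,
	they form a minimal generating set of an open uniform subgroup $U'$.
	For every $a \ge 0$, the elements $g_{j}^{p^{a}}$ then generate
	a subgroup of index $p^{r a}$ in $U'$ (\cite[Chapters 3, 4 and 9]{DDMS99}).

	Let $M / F$ be a finite Galois subextension.
	By \eqref{Eq:Rd} and \eqref{Eq:Different},
	its upper breaks above $p$ are at most $b = 2 [F : \Q] \log_{p} \rd(M)$.
	Apply \eqref{Eq:Sen} to the inertia groups containing the $g_{j}$.
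	It gives a constant $c_{0} \ge 0$, independent of $M$,
	such that every $g_{j}^{p^{a}}$ acts trivially on $M$ when $a \ge b + c_{0}$.
	Hence
		\[
			[M : F]
			\le [G : U'] \, p^{r (b + c_{0} + 1)}
			= O \bigl( \rd(M)^{2 r [F : \Q]} \bigr).
			\qedhere
		\]
\end{proof}

\begin{Rmk}
	\label{Rmk:FM}
	Fontaine and Mazur conjecture (\cite[Conjecture 5a]{FM95}) that
	a $p$-adic Lie extension of a number field is finite
	if it is ramified at finitely many primes, none of them above $p$.
	A compact $p$-adic Lie group has an open torsion-free pro-$p$ subgroup.
	So the conjecture, taken for all number fields, says exactly that
	the condition on inertia groups in Theorem \ref{Thm:Global} (\ref{It:GlobalPoly})
	holds whenever $G$ is a Lie group.
	It is therefore equivalent to the following statement:
	a finitely ramified pro-$p$ extension of a number field is a $p$-adic Lie extension
	if and only if it has polynomial growth.
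	Theorem \ref{Thm:Global} proves the ``if'' direction unconditionally.
\end{Rmk}


\end{document}
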